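\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}

\newcommand{\C}{\mathbb{C}}
\newcommand{\hC}{\widehat{\mathbb{C}}}
\newcommand{\Str}{\mathbb{S}}
\newcommand{\hS}{\widehat{S}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{A maximum principle for circle domains with application to the discrete Koebe uniformization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A maximum principle is proved for conformal maps between complements of finite circle packings. It shows that a narrow gap between two disks can be closed, or a tangency opened, at a small quasiconformal cost that does not depend on the number of disks. It follows that Koebe's circle domain conjecture is equivalent to its analogue for circle packings. Combined with two recent preprints on circle domains, this gives two applications. Every triangulation of a planar surface, with an arbitrary set of ends, has a circle packing whose carrier is a circle domain. This packing is unique if the boundary of its carrier is conformally removable.
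\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Uniformization theorems for plane domains tend to have counterparts for circle packings. Koebe's theorem on finitely connected domains led him to the circle packing theorem \cite{Koebe}. The theorem of He-Schramm \cite{HS93} on countably connected domains came together with a packing theorem for triangulations with countably many ends. In both settings, the central difficulty is to control infinitely many circles at once.

Maximum principles provide such control. Luo-Xu-Zheng \cite{LXZ} proved a maximum principle for the conformal factor of a Euclidean discrete conformal structure. They carried it to other settings by first applying an ambient transformation, in their case a dilation, which keeps circles round and makes the comparison strict. In this paper, we apply this idea to configurations in which some disks touch and others are separated by narrow gaps. The resulting estimate lets us pass between circle domains and circle packings with no assumption on the boundary. As applications, we treat the existence and the rigidity of circle packings of triangulations with uncountably many ends.

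\subsection{The discrete Koebe uniformization problem}

A \emph{disk} is a closed round disk in the Riemann sphere $\hC$. A \emph{circle domain} is a domain in $\hC$ each of whose complementary components is a disk or a point.

\begin{definition}\label{Def: packing}
A \emph{packing} in a domain $\Omega\subseteq\hC$ is a family $P=(\Delta_v)_{v\in V}$ of disks contained in $\Omega$, locally finite in $\Omega$, any two of which are disjoint or externally tangent. The components of $\Omega\setminus\bigcup_v\Delta_v$ are its \emph{interstices}. A \emph{circle uniformization} of $(\Omega,P)$ is a homeomorphism of $\Omega$ onto a circle domain which is conformal on the interstices and maps each $\Delta_v$ onto a disk.
\end{definition}

Let $\mathcal T$ be a locally finite simplicial triangulation of a connected planar surface without boundary. A \emph{circle packing of $\mathcal T$} is a packing in a domain $\Omega$ whose disks, tangencies and interstices correspond to the vertices, edges and faces of $\mathcal T$. The domain $\Omega$ is its \emph{carrier}.

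Every $\mathcal T$ has a circle packing, obtained as a limit of finite ones, but this construction says nothing about the shape of the carrier. He-Schramm \cite{HS93} proved that if $\mathcal T$ has at most countably many ends, then it has a circle packing whose carrier is a circle domain, and that this packing is unique. Whether existence holds for every $\mathcal T$ is the discrete form of Koebe's conjecture of 1908. See \cite{Bowers} for the history of the two problems. A proof of Koebe's conjecture itself appeared in a preprint of September 2026.

\begin{theoremA}[\cite{OA1}]
Every domain in $\hC$ is conformally equivalent to a circle domain.
\end{theoremA}

To our knowledge, the discrete problem has remained open. We solve it, using Theorem A as an input.

\begin{theorem}\label{Thm: existence}
Every triangulation of a planar surface has a circle packing whose carrier is a circle domain.
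\end{theorem}

There is no assumption on the ends or on the vertex degrees. Theorem \ref{Thm: existence} is a special case of the following statement, which reduces to Theorem A when $P$ is empty.

\begin{theorem}\label{Thm: general}
For every packing $P$ in a domain $\Omega$, the pair $(\Omega,P)$ has a circle uniformization.
\end{theorem}

\subsection{Rigidity of packings with removable boundary}

A compact set $Z\subset\hC$ is \emph{conformally removable} if every orientation-preserving homeomorphism of $\hC$ that is conformal off $Z$ is a M\"obius transformation. He-Schramm \cite{HS94} proved that a circle domain is rigid if its boundary has $\sigma$-finite length, and conjectured that removability suffices. Ntalampekos-Younsi \cite{NY} proved rigidity under an integrability condition on the quasihyperbolic distance. The general case is the subject of a second recent preprint.

\begin{theoremB}[\cite{OA2}]
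If a circle domain has conformally removable boundary, then every conformal map from it onto a circle domain is a M\"obius transformation.
\end{theoremB}

We have the following counterpart for packings.

\begin{theorem}\label{Thm: rigidity}
Let $\Phi_1$ and $\Phi_2$ be circle uniformizations of $(\Omega,P)$. If $\partial\Phi_1(\Omega)$ is conformally removable, then there is a M\"obius transformation $m$ with $\Phi_2=m\circ\Phi_1$ on all interstices.

In particular, suppose that two circle packings of $\mathcal T$ have circle domains as carriers, and that one of the carriers has removable boundary. Then the packings differ by a M\"obius transformation, possibly composed with a reflection.
\end{theorem}

\subsection{Opening and closing tangencies}

Theorems \ref{Thm: existence} and \ref{Thm: general} depend on Theorem A, and Theorem \ref{Thm: rigidity} depends on Theorem B. We use these two results as stated and do not reprove them. Everything else in the paper is independent of them, including the next two statements.

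\begin{theorem}\label{Thm: reduction}
Let $P$ be a packing in $\Omega$. Opening every tangency of $P$ into a sufficiently long channel gives a planar Riemann surface $S$ with the following property: $(\Omega,P)$ has a circle uniformization if and only if $S$ is conformally equivalent to a circle domain.
\end{theorem}

\begin{corollary}\label{Cor: equivalence}
Theorem A, Theorem \ref{Thm: existence} and Theorem \ref{Thm: general} are equivalent.
\end{corollary}

Viewing a packing as a limit of circle domains with shrinking gaps is Koebe's idea \cite{Koebe}. For infinitely many disks it does not suffice, because a limit of circle domains need not be a circle domain. For instance, a point component may open up into a continuum. Moreover, Theorem A gives no estimate on the uniformizing map, and the gaps must be chosen before that map is known.

We therefore uniformize only once, and then close the gaps one at a time. The maximum principle shows that closing one gap is a nearly conformal motion of the whole sphere, whatever the other disks look like. The errors can be made summable, so the boundary components stay round in the limit.

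The principle that pinching a short curve has little effect elsewhere is familiar from McMullen's work \cite{McMullen} on Kleinian groups, where it rests on an area estimate. An equivalence between Koebe's conjecture and a different geometric problem, a Weyl problem in hyperbolic space, was proved by Luo-Wu \cite{LW}.

\subsection{Organization of the paper}

In Section \ref{Sec: MP}, we prove the maximum principle. In Section \ref{Sec: channel}, we introduce channels and estimate the effect of changing the length of one of them. In Section \ref{Sec: transfer}, we change all the lengths together and prove Theorem \ref{Thm: reduction}. In Section \ref{Sec: applications}, we deduce the existence and rigidity theorems and Corollary \ref{Cor: equivalence}.

\section{Maximum principle for maps between complements of disks}\label{Sec: MP}

In this section, we first describe the derivative of a conformal map along circles and at tangencies. Then we prove the maximum principle.

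\subsection{Behavior along circles and at tangencies}

Let $\Str=\{z\in\C: 0\le\im z\le1\}$.

\begin{lemma}\label{Lem: strip}
There is an absolute constant $C_0$ with the following property. Let $2\le\ell\le\infty$, and let $\psi:(0,\ell)\times[0,1]\to\Str$ be continuous and holomorphic in the interior. Suppose that $\psi$ maps the lower and upper sides into the lower and upper boundary lines of $\Str$, respectively. If $z=x+iy$ and $d=\min\{x,\ell-x\}\ge1$, then
\begin{equation*}
|\im\psi(z)-y|+|\psi'(z)-1|\le C_0e^{-\pi d}.
\end{equation*}
\end{lemma}
\begin{proof}
The function $h=\im\psi-y$ is harmonic, satisfies $|h|\le1$, and vanishes on the horizontal sides. Its sine series in $y$ gives $|h|=O(e^{-\pi d})$ for $d\ge1/2$. Odd reflection in the horizontal sides and the interior gradient estimate give the same bound for $|\nabla h|=|\psi'-1|$ when $d\ge1$.
\end{proof}

In a Euclidean chart, a disk $D$ is a bounded disk of radius $r$, a half-plane, or the exterior of a circle of radius $r$. Its \emph{curvature} is $1/r$, $0$ or $-1/r$, respectively. Below, $\kappa_i$ and $\tilde\kappa_i$ denote the curvatures of $D_i$ and $\tilde D_i$.

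\begin{lemma}\label{Lem: boundary}
The following statements hold.
\begin{description}
\item[(a)] Let $f$ be conformal on the outer side of an arc of $\partial D_1$. Suppose that it maps this side outside $\tilde D_1$ and the arc into $\partial\tilde D_1$. If $n$ is the unit normal pointing out of $D_1$, then along the arc
\begin{equation}\label{Eq: normal}
\partial_n\ln|f'|=\tilde\kappa_1|f'|-\kappa_1.
\end{equation}
\item[(b)] Let $D_1,D_2$ be tangent at $p\in\C$, and let $\tilde D_1,\tilde D_2$ be tangent at $\tilde p\in\C$. Suppose that $f$ maps one of the two cusps at $p$ conformally into the complement of $\tilde D_1\cup\tilde D_2$, and maps its side on $\partial D_i$ into $\partial\tilde D_i$. Then, as $z\to p$ in the cusp, $f(z)\to\tilde p$ and
\begin{equation}\label{Eq: cusp}
|f'(z)|\longrightarrow\frac{\kappa_1+\kappa_2}{\tilde\kappa_1+\tilde\kappa_2}\in(0,\infty).
\end{equation}
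\end{description}
\end{lemma}
\begin{proof}
\textbf{(a):} The map extends conformally across the arc by reflection. Formula (\ref{Eq: normal}) is the transformation law of geodesic curvature under the conformal change of metric $|f'|\,|dz|$.

\textbf{(b):} Choose $\mu(z)=p+a/(z-z_0)$ mapping $\{\im z\le0\}$ onto $D_1$ and $\{\im z\ge1\}$ onto $D_2$. Then $\kappa_1=2\im z_0/|a|$ and $\kappa_2=2(1-\im z_0)/|a|$, so $\kappa_1+\kappa_2=2/|a|$. Define $\tilde\mu$ and $\tilde a$ in the same way.

By Lemma \ref{Lem: strip}, the map $g=\tilde\mu^{-1}\circ f\circ\mu$ satisfies $g'\to1$ and $g(z)-z=O(1)$ at the end of the half-strip. Since $|\mu'(z)|\sim|a|/|z|^2$, we obtain $f\to\tilde p$ and $|f'|\to|\tilde a|/|a|$.
\end{proof}

\subsection{The maximum principle}

Let $D_1,D_2$ be disjoint or externally tangent disks. Let $Q\subset\C$ be a compact Jordan domain outside their interiors, bounded by an arc of $\partial D_1$, an arc of $\partial D_2$, and two disjoint analytic arcs called \emph{cuts}. Let $D_3,\dots,D_k\subset Q$ be disks with disjoint interiors that do not meet the cuts. We call them \emph{holes}. They may touch each other and $D_1,D_2$. Set
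\begin{equation*}
Q_0=Q\setminus\bigcup_{i\ge3}\inte D_i.
\end{equation*}
This is a compact connected set, although its interior may be disconnected. Let $\tilde Q_0$ be a second set of this kind.

\begin{theorem}\label{Thm: MP}
Let $f:Q_0\to\tilde Q_0$ be a homeomorphism which is conformal in the interior and near the cuts, and which maps $Q\cap\partial D_i$ onto $\tilde Q\cap\partial\tilde D_i$ for all $i$. Let $M=\sup|f'|$. If
\begin{equation}\label{Eq: strict}
\kappa_1<M\tilde\kappa_1\quad\text{and}\quad\kappa_2<M\tilde\kappa_2,
\end{equation}
then $M$ is attained on a cut.
\end{theorem}
\begin{proof}
By reflection and Lemma \ref{Lem: boundary} (b), the function $|f'|$ extends to a positive continuous function on $Q_0$. If a hole has radius $r_i$ and its image has radius $\tilde r_i$, then
\begin{equation}\label{Eq: mean}
\frac{\kappa_i}{\tilde\kappa_i}=\frac{\tilde r_i}{r_i}=\frac1{2\pi r_i}\int_{\partial D_i}|f'|\,|dz|\le M.
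\end{equation}
Together with (\ref{Eq: strict}), this shows that $\kappa_i\le M\tilde\kappa_i$ for every $i$. Equality holds only if $D_i$ is a hole and $|f'|\equiv M$ on $\partial D_i$.

In the case of equality, (\ref{Eq: normal}) shows that the harmonic function $\ln|f'|$ is constant on $\partial D_i$ and has zero normal derivative there. By Hopf's lemma, $|f'|\equiv M$ on every component of $\inte Q_0$ adjacent to $D_i$.

Suppose that the non-empty closed set $Z=\{|f'|=M\}$ misses the cuts. We show that it is open in $Q_0$. Let $p\in Z$.
\begin{enumerate}
\item If $p$ is an interior point, the usual maximum principle applies.
\item If $p$ lies on exactly one circle $\partial D_i$, then $\partial_n\ln|f'|\le0$ at $p$. By (\ref{Eq: normal}), $M\tilde\kappa_i\le\kappa_i$. Hence equality holds for $i$.
\item If $p\in D_i\cap D_j$, then $\kappa_i+\kappa_j=M(\tilde\kappa_i+\tilde\kappa_j)$ by (\ref{Eq: cusp}). Hence equality holds for both $i$ and $j$.
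\end{enumerate}
In each case $Z$ contains a neighborhood of $p$. Therefore $Z=Q_0$, which is a contradiction.
\end{proof}

\begin{remark}
By (\ref{Eq: mean}), the mean of $|f'|$ on a circle is the ratio of the radii, whose logarithm is the discrete conformal factor of \cite{LXZ}. Theorem \ref{Thm: MP} is thus an analogue of their Euclidean maximum principle, for interstices of any shape. Comparison theorems for conformal maps between circle domains were obtained by He-Schramm \cite{HS93} using the fixed point index. What we need here is that two of the circles may be incomplete, and that the conclusion does not involve the number or the sizes of the holes.
\end{remark}

\section{Changing the length of one channel}\label{Sec: channel}

In this section, we fix a packing $P=(\Delta_v)_{v\in V}$ in a domain $\Omega$. We define the surfaces obtained by opening its tangencies, and then apply Theorem \ref{Thm: MP} to finite approximations of them.

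\subsection{Channels, realizations and compact models}

Let $E$ be the set of points of tangency of $P$. It is closed and discrete in $\Omega$. For $e\in\Delta_v\cap\Delta_w$, choose a M\"obius coordinate $z$ in which
\begin{equation*}
e=\infty,\qquad\Delta_v=\{\im z\le0\},\qquad\Delta_w=\{\im z\ge1\}.
\end{equation*}
Choose $a_e>1$ so large that the disks $N_e=\{|z|\ge a_e\}$ lie in $\Omega$, are pairwise disjoint and locally finite in $\Omega$, and $N_e$ meets no disk of $P$ other than $\Delta_v$ and $\Delta_w$. The two half-strips $\{z\in\Str:|\re z|\ge a_e\}$ lie in $N_e$. The \emph{depth} of a point in them is $|\re z|-a_e$, and $e$ has infinite depth.

Let $L=(L_e)\in(2,\infty]^E$. Remove the interiors of the disks from $\Omega$. For each $e$ with $L_e<\infty$, also remove the points of depth greater than $L_e/2$, and glue the two new vertical edges by a translation. Denote the result by $S(L)$.

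The half-strips at $e$ have become a rectangle of length $L_e$ and height $1$, called the \emph{channel} of $e$. If $L_e=\infty$, then nothing is changed. In that case we call $e$ a \emph{node}, and the channel consists of $e$ and the two half-strips.

Each circle $\partial\Delta_v$ gives a closed curve $c_v$ in $S(L)$. Attaching a topological disk along each $c_v$ yields a surface $\hS(L)$ homeomorphic to $\Omega$. If every $L_e$ is finite, then $\inte S(L)$ is a connected planar Riemann surface.

For $t=(t_e)$ with $0\le t_e<L_e/2$, the \emph{core} $X(t)$ is obtained from $S(L)$ by removing from each channel the points of depth greater than $t_e$. It does not depend on $L$, and its interior meets every component of $\inte S(L)$.

\begin{definition}
A \emph{realization} of $S(L)$ is an embedding $\varphi:\hS(L)\to\hC$ which is conformal on $\inte S(L)$ and maps each attached disk onto a disk $D_v$. It is \emph{circular} if its image is a circle domain.
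\end{definition}

The circular realizations of $S(\infty)$ are exactly the circle uniformizations of $(\Omega,P)$.

Given a realization $\varphi$ of $S(L)$, choose a finite set $V_0\subseteq V$ and finitely many pairwise disjoint disks $B_j$ outside the image of $\varphi$. The set
\begin{equation*}
\Sigma=\hC\setminus\Big(\bigcup_{v\in V_0}\inte D_v\cup\bigcup_j\inte B_j\Big)
\end{equation*}
contains a copy of $S(L)$. Suppose that $L'$ differs from $L$ only at tangencies between disks indexed by $V_0$. Replacing the corresponding channels in $\Sigma$ gives a compact space $\Sigma(L')\supseteq S(L')$, which we call a \emph{compact model}. A \emph{realization} of $\Sigma(L')$ is a homeomorphism onto the complement of the open disks of a finite packing in $\hC$, which is conformal in the interior and maps each boundary curve onto a circle.

Finally, for each $e\in\Delta_v\cap\Delta_w$ we fix a path $\alpha_e$ that joins the two ends of the channel from the outside. The set
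\begin{equation*}
\Omega\setminus\Big(\Delta_v\cup\Delta_w\cup\bigcup_{e'\in E}N_{e'}\Big)
\end{equation*}
is connected, because we have removed a locally finite family of disjoint continua, none of which separates the sphere. The path $\alpha_e$ starts on the midline of one half-strip at depth $1$ and follows the midline out of $N_e$. It then runs through the above set, and enters the other half-strip along the midline, ending at depth $1$. We choose it piecewise smooth and transverse to the circles, so that it crosses them finitely many times.

\subsection{The estimate for one channel}

Consider a realization of a compact model $\Sigma(L')$ and a tangency $e$ between disks with indices $v,w\in V_0$. Denote the realized disks again by $D_v$ and $D_w$. If $L'_e<\infty$, choose a M\"obius coordinate in which
\begin{equation*}
D_v=\{|z+iR|\le R\},\qquad D_w=\{|z+iR|\ge R+1\}.
\end{equation*}
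We call it a \emph{normal chart}. The function
\begin{equation*}
\zeta(z)=i\,\frac{\log\big(1+z/(iR)\big)}{\log(1+1/R)}
\end{equation*}
identifies the universal cover of the annulus between the two disks with $\Str$. We call $|d\zeta|$ the \emph{flat metric}. As $R\to\infty$, the function $\zeta$ converges to the identity, with its derivatives, on bounded sets. If $L'_e=\infty$, we set $R=\infty$, take $D_v$ and $D_w$ to be the half-planes bounding $\Str$, and set $\zeta=z$.

For $1\le t<L'_e/2$, let $Q(t)$ be the closed region between $D_v$ and $D_w$, with the part of the channel of depth greater than $t$ removed. It is a Jordan domain bounded by two circular arcs and two cuts, and it contains all the other disks of the realization.

\begin{lemma}\label{Lem: extent}
There is a constant $C$, independent of $L'$ and of the realization, such that the following hold whenever $L'_e\ge C$.
\begin{description}
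\item[(a)] $2\pi(R+1)\ge L'_e-C$.
\item[(b)] On a lift of $Q(t)$ to $\Str$, the function $\re\zeta$ varies by at most $2t+C$.
\end{description}
If $V_0$ contains the indices of all disks met by $\alpha_e$, then $C$ depends only on $(\Omega,P)$ and $e$. In particular, it is then independent of $\varphi$, $V_0$ and the disks $B_j$.
\end{lemma}
\begin{proof}
\textbf{(a):} Assume that $L'_e<\infty$. By Lemma \ref{Lem: strip}, the lower side of the channel has flat length at least $L'_e$ minus an absolute constant. It is embedded in $\partial D_v$, whose flat length is $2\pi/\log(1+1/R)\le2\pi(R+1)$.

\textbf{(b):} By (a), we may assume that $R\ge1$. Then $|d\zeta|\le2|dz|$ between the two disks. A disk lying between them has Euclidean diameter at most $1$, and hence flat diameter at most $2$.

Suppose first that $V_0$ contains the indices of the disks met by $\alpha_e$. The part of $\alpha_e$ outside the open disks of $P$ consists of finitely many compact arcs. There is a radius $\rho_e>0$, depending only on $(\Omega,P)$ and $e$, such that the realization is univalent on the disk of spherical radius $\rho_e$ about each point of these arcs. Near a point where $\alpha_e$ crosses a circle, we use the extension by reflection, which maps the added part into the corresponding realized disk.

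All these univalent maps take values between $D_v$ and $D_w$, so they lift to $\Str$. Since $\Str$ has width $1$, Koebe's one-quarter theorem bounds their derivatives. Thus the arcs have bounded flat length. Joining them by chords of the realized disks, we obtain a path in $Q(1)$ of bounded flat length that connects the two cuts at depth $1$.

If $\alpha_e$ meets a disk with index $u\notin V_0$, we replace each of its arcs in that disk by a chord of $D_u\subset\Sigma$. The realization is conformal near the chord, and the same argument gives a bound that depends on $\Sigma$ but not on $L'$.

By Lemma \ref{Lem: strip}, each cut at depth $t$ lies within flat distance $t+O(1)$ of the corresponding end of this path. The lift of $Q(t)$ is the part of $\Str$ between the two cuts. This proves (b).
\end{proof}

The next lemma is the main estimate of the paper.

\begin{lemma}\label{Lem: key}
Given $C$ and $\varepsilon>0$, there exist $t\ge1$ and $L_0>2t+4$ with the following property. Suppose that $L'$ and $L''$ differ only at $e$, that $L'_e,L''_e\in[L_0,\infty]$, and that Lemma \ref{Lem: extent} holds at $e$ with the constant $C$. Let $\varphi'$ and $\varphi''$ be realizations of $\Sigma(L')$ and $\Sigma(L'')$. Then there is an $e^{\varepsilon}$-quasiconformal homeomorphism $F$ of $\hC$ such that
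\begin{equation*}
\varphi''=F\circ\varphi'
\end{equation*}
outside the part of the channel of $e$ of depth greater than $t$.
\end{lemma}
\begin{proof}
Fix a small $\eta>0$, and choose $t\ge1$ with $C_0e^{-\pi t}<\eta$. The constants in $O(\eta)$ below are absolute. Each step may require $L_0$ to be larger, in terms of $C$ and $\eta$ only.

Use normal charts for the two realizations, and mark the objects belonging to $\varphi''$ with a tilde. By Lemma \ref{Lem: extent} (a), $R$ and $\tilde R$ tend to infinity with $L_0$. Rotate each chart about the common center of its circles, or translate it horizontally if the circles are lines. By Lemma \ref{Lem: extent} (b), we can arrange in this way that $Q=Q(t+1)$ and $\tilde Q=\tilde Q(t+1)$ lie in
\begin{equation*}
U=\{|z|\le2t+C+10\}.
\end{equation*}
The map $f=\varphi''\circ(\varphi')^{-1}:Q_0\to\tilde Q_0$ is of the kind considered in Theorem \ref{Thm: MP}.

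Set $g=\tilde\zeta\circ f\circ\zeta^{-1}$. By Lemma \ref{Lem: strip}, on the parts of the channel with depth in $[t,t+1]$ we have
\begin{equation}\label{Eq: ends}
|g'-1|+|\im g-\im\zeta|=O(\eta).
\end{equation}
In particular, $|f'|=1+O(\eta)$ on the cuts of $Q$.

\textbf{Step 1:} We show that $|f'|=1+O(\eta)$ on all of $Q_0$.

Condition (\ref{Eq: strict}) need not hold for $f$, because the four incomplete circles are almost straight. We make it hold by bending the target. Let
\begin{equation*}
m(z)=-\frac{s^2}{z-s-i/2},
\end{equation*}
where $s>0$ is so large that the pole lies outside $U$ and $\big||m'|-1\big|<\eta$ on $U$. The map $m$ sends each of the half-planes $\{\im z\le0\}$ and $\{\im z\ge1\}$ onto a bounded disk of radius $s^2$. Hence, for large $L_0$, the disks $m(\tilde D_v)$ and $m(\tilde D_w)$ have curvature at least $1/(2s^2)$. The disks $D_v$ and $D_w$ have curvature at most $1/R$, which is less than $1/(2s^2)$ for large $L_0$.

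Let $M=\sup_{Q_0}|(m\circ f)'|$. If $M\ge1$, then (\ref{Eq: strict}) holds for $m\circ f$, and Theorem \ref{Thm: MP} shows that $M$ is attained on a cut. Thus $M\le1+O(\eta)$ in all cases, and so $|f'|\le1+O(\eta)$. The same argument applied to $f^{-1}$ gives the lower bound.

\textbf{Step 2:} We extend $f$ over the holes.

If a hole has center $c$ and radius $r$, and its image has center $\tilde c$ and radius $\tilde r$, set
\begin{equation*}
f(c+\tau re^{i\theta})=\tilde c+\tau\big(f(c+re^{i\theta})-\tilde c\big),\qquad0\le\tau\le1.
\end{equation*}
The radial and angular derivatives are orthogonal. The corresponding stretch factors are $\tilde r/r$ and $|f'(c+re^{i\theta})|$. Both equal $1+O(\eta)$, by Step 1 and (\ref{Eq: mean}). Finitely many circles are removable, so we obtain a $(1+O(\eta))$-quasiconformal homeomorphism $f:Q\to\tilde Q$.

\textbf{Step 3:} We extend $f|_{Q(t)}$ to the sphere.

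By (\ref{Eq: ends}), on each of the two parts of the channel with depth in $[t,t+1]$, the map $g$ is $O(\eta)$-close in $C^1$ to a real translation. Interpolate between $g$ and that translation with a cutoff function of $\re\zeta$, and continue by the translation. This gives a $(1+O(\eta))$-quasiconformal homeomorphism of $\Str$ that preserves both boundary lines and agrees with $g$ on $\zeta(Q(t))$. Repeated reflection extends it to a homeomorphism $G$ of $\C$ with the same dilatation.

For large $L_0$, the maps $\zeta$ and $\tilde\zeta$ are $C^1$-close to the identity on a fixed neighborhood of $U$. Using a cutoff again, we see that they agree on $U$ with $(1+\eta)$-quasiconformal homeomorphisms $H$ and $\tilde H$ of $\C$. The map $F=\tilde H^{-1}\circ G\circ H$ agrees with $f$ on $Q(t)$, and its dilatation is $1+O(\eta)$. It remains to take $\eta$ small in terms of $\varepsilon$.
\end{proof}

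\begin{remark}
The map $m$ plays the role of the dilation in the proofs of the hyperbolic maximum principles of He \cite{He} and Luo-Xu-Zheng \cite{LXZ}. It preserves the roundness of all the holes and changes the derivative very little, but it makes the comparison strict on the two incomplete circles.
\end{remark}

\subsection{Limits of realizations}

\begin{lemma}\label{Lem: limit}
Let $L^n\to L'$ coordinatewise, with $L^n_e=L'_e$ for large $n$ whenever $L'_e<\infty$. Let $\varphi_n:\hS(L^n)\to\hC$ be embeddings that are conformal on $\inte S(L^n)$. Suppose that each attached disk is mapped onto a disk for all large $n$, and that $\varphi_n$ converges locally uniformly on a core to an injective map. Then this limit extends to a realization of $S(L')$. The same holds for realizations of compact models $\Sigma(L^n)$.
\end{lemma}
\begin{proof}
Every compact subset of $S(L')$ that contains no node lies in $S(L^n)$ for large $n$. Each component of $\inte S(L')$ contains an open set on which the univalent maps $\varphi_n$ converge to a non-constant limit. By Montel's and Hurwitz's theorems, they converge on the whole component to a univalent map $\varphi'$.

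The core contains an arc of each $c_v$. Hence the corresponding disks converge to a non-degenerate disk $D'_v$. By reflection, the convergence extends across $c_v$ away from the nodes, and $\varphi'$ is conformal there. The open disks $\inte D'_v$ and the images of the components of $\inte S(L')$ are pairwise disjoint, since this holds before passing to the limit.

Let $e$ be a node of $S(L')$ between $v$ and $w$. The proof of Lemma \ref{Lem: extent} (a) shows that the parameter $R$ of the two approximating disks tends to infinity. The limit disks do not cover the sphere, so $D'_v$ and $D'_w$ are tangent. By Lemma \ref{Lem: boundary} (b), $\varphi'$ tends to their point of tangency along both half-strips. Since $\varphi'$ preserves orientation, the half-strips approach this point from opposite sides. Thus $\varphi'$ extends continuously over the nodes.

The resulting map $c_v\to\partial D'_v$ is locally strictly monotone. It is injective away from the nodes, because the adjacent parts of $\inte S(L')$ have disjoint images. Hence it is a homeomorphism, and we extend it over the attached disk. The extended map is a local homeomorphism of $\hS(L')$ which is injective on a dense open set. Therefore it is an embedding.

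For compact models the argument is identical, the core being obtained by removing the deep parts of the channels that vary.
\end{proof}

\begin{lemma}\label{Lem: finite}
Every compact model $\Sigma(L')$ has a realization.
\end{lemma}
\begin{proof}
If there are no nodes, this is Koebe's theorem for finitely connected domains. Otherwise, let $e_1,\dots,e_k$ be the nodes. Whenever we give their channels finite lengths, we obtain a compact model without nodes, which has a realization. Let $\varphi_\lambda$ be a realization when all $k$ lengths equal $\lambda$.

Apply Lemma \ref{Lem: key} with $\varepsilon=1$ to one channel at a time. We find $t$ and $\lambda_0$ such that, for all $\lambda\ge\lambda_0$,
\begin{equation*}
\varphi_\lambda=G_\lambda\circ\varphi_{\lambda_0}
\end{equation*}
outside the parts of these channels of depth greater than $t$, where $G_\lambda$ has dilatation at most $\exp(k)$. After composing with M\"obius transformations, we may assume that the maps $G_\lambda$ fix three points. They then converge to a homeomorphism along a sequence $\lambda\to\infty$, and Lemma \ref{Lem: limit} applies.
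\end{proof}

\section{Changing the lengths of all channels}\label{Sec: transfer}

In this section, we prove a quantitative form of Theorem \ref{Thm: reduction}. It is essential that the thresholds $L^0_e$ below are chosen before any realization is given.

\begin{theorem}\label{Thm: transfer}
Let $P$ be a packing in $\Omega$, and let $K>1$. There exist numbers $t_e\ge1$ and $L^0_e\in(2t_e,\infty)$, for $e\in E$, with the following property. Suppose that $L_e,L'_e\in[L^0_e,\infty]$ for all $e$, and that $\varphi$ is a circular realization of $S(L)$. Then there are a circular realization $\varphi'$ of $S(L')$ and a $K$-quasiconformal homeomorphism $F$ of $\hC$ such that
\begin{equation*}
\varphi'=F\circ\varphi\ \text{ on }X(t),\qquad\varphi'(\hS(L'))=F\big(\varphi(\hS(L))\big).
\end{equation*}
\end{theorem}
\begin{proof}
The set $E$ is countable, so we can choose $\varepsilon_e>0$ with $\sum_e\varepsilon_e\le\ln K$. Let $C_e$ be the constant of Lemma \ref{Lem: extent} that depends only on $(\Omega,P)$ and $e$. Let $t_e$ and $L^0_e$ be given by Lemma \ref{Lem: key} for $C_e$ and $\varepsilon_e$. Write $X=X(t)$ and $\Omega_0=\varphi(\hS(L))$. Let $B_1,B_2,\dots$ be the complementary components of $\Omega_0$ that are disks. There are at most countably many.

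\textbf{Step 1:} We construct finite approximations.

Let $V_n$ be finite sets increasing to $V$. Let $E_n$ consist of those $e$ for which $V_n$ contains the indices of the two disks at $e$ and of all disks met by $\alpha_e$. The sets $E_n$ are finite and increase to $E$. Let $L^n$ equal $L'$ on $E_n$ and $L$ elsewhere. Let $\Sigma_n$ be the compact model defined by $\varphi$, $V_n$ and the disks $B_j$ with $j\le n$.

The inclusion $\Sigma_n\subset\hC$ is a realization of $\Sigma_n(L)$. Change the lengths of the channels in $E_n$ from $L_e$ to $L'_e$, one at a time. Every intermediate model has a realization by Lemma \ref{Lem: finite}, and Lemma \ref{Lem: key} applies at every step.

Composing the resulting maps, we obtain a realization of $\Sigma_n(L^n)$ and a $K$-quasiconformal homeomorphism $F_n$ of $\hC$ that agree outside the deep parts of the channels in $E_n$. In particular, $F_n(\partial B_j)$ is a circle for $j\le n$. The realization induces an embedding $\varphi_n$ of $\hS(L^n)$ which is conformal on $\inte S(L^n)$, maps the attached disks indexed by $V_n$ onto disks, and satisfies
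\begin{equation*}
\varphi_n=F_n\circ\varphi\quad\text{on }X.
\end{equation*}

\textbf{Step 2:} We pass to the limit.

Compose with M\"obius transformations so that every $F_n$ fixes three given points. A subsequence of $F_n$ converges uniformly to a $K$-quasiconformal homeomorphism $F$. Each Jordan curve $F(\partial B_j)$ is a limit of circles, so it is a circle. Point components of $\hC\setminus\Omega_0$ are mapped to points. Hence $F(\Omega_0)$ is a circle domain.

By Lemma \ref{Lem: limit}, the map $F\circ\varphi|_X$ extends to a realization $\varphi'$ of $S(L')$. It remains to show that the image $\Omega'$ of $\varphi'$ is $F(\Omega_0)$.

\textbf{Step 3:} We identify the image.

We claim that the boundary of the image of any realization $\psi$ is determined by the core. More precisely, it equals the set $A_\psi$ of limits of sequences $\psi(x_j)$, where $x_j\in X$ leaves every compact set.

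The set $A_\psi$ is closed and is contained in the boundary. Conversely, let $p$ be a boundary point, and take a point $q$ of the image near $p$. Follow the short geodesic segment from $q$ towards $p$ until it first reaches a boundary point $p'$. This gives a ray that leaves every compact subset of the image.

The closures of the deep parts of the channels are compact, pairwise disjoint and locally finite. Thus no tail of the ray is contained in their union. So the ray meets $\psi(X)$, or one of the realized disks, arbitrarily close to $p'$. In the first case $p'\in A_\psi$. In the second case it meets infinitely many disks. Their diameters tend to zero because their interiors are disjoint, and each of them cont' a point of $\psi(X)$ on its boundary. Again $p'\in A_\psi$. Letting $q\to p$ proves the claim.

Applying the claim to $\varphi$ and $\varphi'$ gives
\begin{equation*}
\partial\Omega'=A_{\varphi'}=F(A_\varphi)=\partial F(\Omega_0).
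\end{equation*}
The domains $\Omega'$ and $F(\Omega_0)$ intersect and have the same boundary, so they are equal.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{Thm: reduction}:}
Take $K=2$ in Theorem \ref{Thm: transfer}, choose finite lengths $L_e\ge L^0_e$, and set $S=\inte S(L)$. By that theorem, $S(\infty)$ has a circular realization if and only if $S(L)$ has one. A circular realization of $S(L)$ maps $S$ conformally onto a circle domain.

Conversely, let $\varphi$ be a conformal map of $S$ onto a circle domain. Each curve $c_v$ has an annular collar in $S$ of finite modulus. It therefore corresponds to an isolated complementary component of $\varphi(S)$ that is not a point, hence to a disk $D_v$. The map extends to a homeomorphism $c_v\to\partial D_v$, and then over the attached disk. The image $\varphi(S)\cup\bigcup_vD_v$ is again a circle domain, so the extension is a circular realization.
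\qed

\section{Existence and rigidity of infinite circle packings}\label{Sec: applications}

In this section, we prove the remaining results stated in the introduction.

\subsection{Existence}

\mbox{}

\noindent\textbf{Proof of Theorem \ref{Thm: general}:}
The surface $S$ in Theorem \ref{Thm: reduction} is planar. By Koebe's general uniformization theorem, it is conformally equivalent to a domain in $\hC$. By Theorem A, it is conformally equivalent to a circle domain. Now Theorem \ref{Thm: reduction} applies.
\qed

\medskip
\noindent\textbf{Proof of Theorem \ref{Thm: existence}:}
If $\mathcal T$ is finite, this is Koebe's circle packing theorem \cite{Koebe}. Otherwise, we recall the standard construction of some circle packing of $\mathcal T$.

Exhaust $\mathcal T$ by finite subcomplexes, and extend each to a triangulation of the sphere. Pack these triangulations, placing $\infty$ in the interstice of an added face and making the disk of a fixed vertex the unit disk. The ring lemma of Rodin-Sullivan \cite{RS} bounds the ratio of the radii of two adjacent disks in terms of the degrees of their vertices. Hence a subsequence of the packings converges disk by disk to non-degenerate disks.

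In the limit, the disks and the interstices of the faces have disjoint interiors, and each disk is surrounded by its neighbors and the interstices between them. Their union is therefore a domain $\Omega$, and the disks form a circle packing $P$ of $\mathcal T$ with carrier $\Omega$.

By Theorem \ref{Thm: general}, the pair $(\Omega,P)$ has a circle uniformization $\Phi$. The disks $\Phi(\Delta_v)$ form a circle packing of $\mathcal T$ whose carrier is the circle domain $\Phi(\Omega)$.
\qed

\medskip
\noindent\textbf{Proof of Corollary \ref{Cor: equivalence}:}
We have shown that Theorem A implies Theorem \ref{Thm: general}, which implies Theorem \ref{Thm: existence}. The remaining implication uses only standard tools.

Assume Theorem \ref{Thm: existence}, and let $\Omega\subseteq\C$ be a domain. Subdividing a Whitney decomposition, or a square grid if $\Omega=\C$, we triangulate $\Omega$ by Euclidean triangles whose angles are bounded below. This triangulation has bounded degree.

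Take a circle packing of it whose carrier $\Omega'$ is a circle domain with $\infty\notin\Omega'$. The triangles spanned by the centers of the disks tile $\Omega'$, and their angles are bounded below by the ring lemma. After a reflection if necessary, the simplicial map $\Omega\to\Omega'$ is quasiconformal. Sibner \cite{Sibner} proved that a domain quasiconformally equivalent to a circle domain is conformally equivalent to a circle domain. This gives Theorem A for $\Omega$.
\qed

\subsection{Rigidity}

We use the fact that a quasiconformal homeomorphism of $\hC$ maps conformally removable compact sets to conformally removable compact sets; see \cite{Younsi}.

\medskip
\noindent\textbf{Proof of Theorem \ref{Thm: rigidity}:}
Fix $K>1$, and apply Theorem \ref{Thm: transfer} with $L=\infty$ and $L'=L^0$ to both $\Phi_1$ and $\Phi_2$. We obtain circular realizations $\varphi_1,\varphi_2$ of $S(L^0)$ and $K$-quasiconformal homeomorphisms $F_1,F_2$ of $\hC$ with
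\begin{equation*}
\varphi_j=F_j\circ\Phi_j\quad\text{on }X(t),\qquad j=1,2.
\end{equation*}
The sets $W_j=\varphi_j(\inte S(L^0))$ are circle domains, and $\varphi_2\circ\varphi_1^{-1}$ maps $W_1$ conformally onto $W_2$.

The boundary of $W_1$ is the union of the removable set $Z=F_1(\partial\Phi_1(\Omega))$ and a family of disjoint circles that is locally finite in $\hC\setminus Z$. A homeomorphism that is conformal off $\partial W_1$ is conformal across each of these circles by Morera's theorem. It is then conformal off $Z$, and hence is a M\"obius transformation. Thus $\partial W_1$ is removable.

By Theorem B, $\varphi_2=m_K\circ\varphi_1$ on $\inte S(L^0)$ for some M\"obius transformation $m_K$. Therefore
\begin{equation*}
\Phi_2=G_K\circ\Phi_1\quad\text{on }X(0),\qquad G_K=F_2^{-1}\circ m_K\circ F_1.
\end{equation*}
The map $G_K$ is $K^2$-quasiconformal, and its restriction to $\Phi_1(X(0))$ does not depend on $K$. As $K\to1$, a subsequence of $G_K$ converges to a M\"obius transformation $m$ with $\Phi_2=m\circ\Phi_1$ on $X(0)$. Every interstice meets the interior of $X(0)$, so the identity holds on all interstices.

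Finally, let $P_1$ and $P_2$ be circle packings of $\mathcal T$ whose carriers are circle domains, the first with removable boundary. After a reflection, we may assume that they induce the same orientation on $\mathcal T$. For each face, there is a M\"obius transformation taking the three disks and the interstice of $P_1$ to those of $P_2$. These maps agree at the points of tangency. Together they map each circle of $P_1$ homeomorphically onto the corresponding circle of $P_2$, so they extend over the disks to a circle uniformization of $P_1$. The identity is another one. By the first part, $P_2=m(P_1)$ for a M\"obius transformation $m$.
\qed

\end{document}
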